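\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\calO}{\mathcal O}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Gal}{\operatorname{Gal}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\title[A polylogarithmic bound for periods]{A polylogarithmic bound for the periods of quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $c$ be an algebraic integer of degree $D$. We prove that every cycle of $z^2+c$ in the field $\Q(c)$ has length at most $C(\log 2D)^2$, where $C$ is an absolute constant. Reduction modulo a prime above $2$ gives the bound $2D$, and cycles of length greater than $\log_2D$ do occur. More generally, if $\alpha$ is any periodic point of $z^2+c$ and $D$ denotes the degree of $\Q(\alpha,c)$, then one of the next $C(\log 2D)^2$ points in the orbit of $\alpha$ is conjugate to $\alpha$ over $\Q(c)$. We also show that the parameters for which a given algebraic integer has period $n$ have degree exponential in $n$. All of these results are unconditional and effective.
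\end{abstract}

\maketitle

\section{Introduction}\label{intro_section}

Let $K$ be a number field, let $c\in K$, and write $f_c^j$ for the $j$-th iterate of the polynomial $f_c(z)=z^2+c$. An element $\alpha\in K$ is \textit{preperiodic} under $f_c$ if its forward orbit is finite. The orbit then consists of a tail of $m\ge0$ points followed by a cycle of $n\ge 1$ points. We call $m$ the \textit{preperiod} and $n$ the \textit{period} of $\alpha$, and we say that $\alpha$ is \textit{periodic} when $m=0$. The uniform boundedness conjecture of Morton and Silverman \cite{morton-silverman} predicts that $m$ and $n$ are bounded in terms of $D=[K:\Q]$ alone. This article concerns the size of such a bound as a function of $D$.

For general $c$ the conjecture is open even over $\Q$. There one expects $n\le3$ \cite{fps,poonen}; periods $4$ and $5$ were excluded by Morton \cite{morton} and by Flynn-Poonen-Schaefer \cite{fps}. Looper \cite{looper} obtained a uniform bound assuming a generalization of the $abc$ conjecture. Zhang \cite{zhang} recently proved one unconditionally for $z^d+c$ over any fixed number field when $d\ge4$.

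One approach to quadratic polynomials is to compare $K$ with its completions. Krumm \cite{krumm} asked whether the completions determine which periods occur in $K$. He conjectured that over $\Q$ every period $n>3$ is excluded by infinitely many primes, and proved this for $n=4$; the case $n=5$ was completed by Panraksa \cite{panraksa}. When $c$ is an algebraic integer, one completion is enough to give a uniform bound over every number field. If a prime of $K$ above $2$ has residue degree $r$, then $n$ divides $2r$; see \cite{morton-silverman} and, for a detailed account, Rajagopal-Zhang \cite{rajagopal-zhang}. Therefore
\begin{equation}\label{local_bound}
n\le 2D.
\end{equation}
The global method of Benedetto \cite{benedetto} gives a bound of similar size, namely $O(D\log 2D)$, for the total number of preperiodic points.

There are two obstacles to improving \eqref{local_bound}. The first is that the completion does contain cycles of length at least $r$, and $r$ may equal $D$. The second is that periods in number fields can grow linearly with the degree, as Hutz and Ingram \cite{hutz-ingram} observed: a primitive $3^j$-th root of unity has both degree and period $2\cdot3^{j-1}$ under $f_0$. In this example, however, the field $K$ is much larger than $\Q(c)$, the field of moduli of $f_c$. Our main result is that over the field of moduli the bound \eqref{local_bound} is very far from the truth.

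\begin{thm}\label{main_thm}
There is an absolute constant $C$ with the following property. If $c$ is an algebraic integer of degree $D$, then every finite orbit of $f_c$ in $\Q(c)$ has at most $C(\log 2D)^2$ elements.
\end{thm}

Cycles of length greater than $\log_2D$ occur for arbitrarily large $D$ (see \S\ref{conj_section}), so the exponent $2$ cannot be replaced by any number less than $1$. Theorem \ref{main_thm} is a special case of the next statement, which allows larger fields and odd primes of bad reduction. It says that a long cycle can exist only if it is rotated by the Galois group, as in the example of roots of unity.

\begin{thm}\label{general_thm}
There is an absolute constant $C$ with the following property. Let $S$ be a finite set of odd prime numbers, let $s=\#S+1$, and let $c$ be an algebraic number that is integral at every prime not lying above $S$. Let $\alpha$ be preperiodic under $f_c$, with preperiod $m$ and period $n$, and put $D=[\Q(\alpha,c):\Q]$. Then
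\[m\le Cs\log(2sD)\qquad\text{and}\qquad n\le Cs\,[\Q(\alpha,c):\Q(c)]\,(\log 2sD)^2.\]
If $\alpha$ is periodic, then $f_c^{\nu}(\alpha)$ is conjugate to $\alpha$ over $\Q(c)$ for some $\nu$ with $1\le\nu\le Cs(\log 2sD)^2$.
\end{thm}

The results of \cite{krumm} depend on knowing how the dynatomic polynomial $\Phi_n(z,c)$ can factor for $n\le5$. Theorem \ref{general_thm} restricts this factorization for all $n$, uniformly in $c$.

\begin{cor}\label{factor_cor}
There is an absolute constant $C$ such that, for every algebraic integer $c$ of degree $d$ and every $n\ge1$, each irreducible factor of $\Phi_n(z,c)$ over $\Q(c)$ has degree at least $n/\big(C(\log 2dn)^2\big)$.
\end{cor}

If the point $\alpha$ is held fixed and the parameter varies, our method gives a lower bound of exponential size. The bound supplied by \eqref{local_bound} is only linear in $n$.

\begin{thm}\label{marked_thm}
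For every algebraic integer $\alpha$ there are constants $A>0$ and $B>1$ such that, if $\alpha$ is periodic of period $n$ under $f_c$, then $[\Q(c):\Q]\ge AB^n$.
\end{thm}

All of the constants above are effectively computable. We do not settle the conjectures of Poonen and Krumm over $\Q$. Their open cases concern parameters with even denominator, to which our argument does not apply.

The proof rests on the following observation. Over the $2$-adic integers, the plane curve $f_t^n(z)=z$ is a disjoint union of discs, and a Frobenius automorphism permutes these discs exactly as the dynamics does. The Galois orbits of the different points of a cycle therefore all meet the same discs. If there are many such orbits, then a small integer polynomial that vanishes on a few of them is $2$-adically so small on the others that it vanishes there too. The resulting curve has a component with finite orbit under the dynamics, and the degree of that component is too small to be compatible with Bousch's irreducibility theorem \cite{bousch}. This argument loses a factor equal to the height of $c$. For large heights we use a second auxiliary polynomial, built from expansions at $t=\infty$. The use of Frobenius to force new zeros of an auxiliary polynomial goes back to Dobrowolski \cite{dobrowolski}; see Mello \cite{mello} for recent bounds of Dobrowolski type in dynamics. The second construction is in the tradition of Runge's method, as developed for instance by Bombieri \cite{bombieri}.

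In \S\ref{background_section} we collect what we need about heights and dynatomic polynomials. The spaces of auxiliary polynomials are studied in \S\ref{auxiliary_section}, and the results stated above are proved in \S\ref{period_section}. In \S\ref{conj_section} we discuss how far they are from optimal.

\section{Preliminaries on heights and dynatomic polynomials}\label{background_section}

\subsection{Heights}
Let $K$ be a number field. For each place $v$ of $K$, let $|\cdot|_v$ be the absolute value that extends the usual one on $\Q_v$, let $\C_v$ be a completed algebraic closure of $K_v$, and put $d_v=[K_v:\Q_v]/[K:\Q]$. The product formula states that $\sum_vd_v\log|\theta|_v=0$ for $\theta\in K^\times$. For a parameter $c\in K$ we write
\[h(c)=\sum_vd_v\log\max(1,|c|_v),\qquad \lambda_v=\max(1,|c|_v)^{1/2},\qquad H=\log6+\tfrac12h(c).\]
Thus $\sum_vd_v\log\lambda_v=h(c)/2$. If the orbit of $\alpha$ under $f_c$ is $v$-adically bounded, then
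\begin{equation}\label{escape}
|\alpha|_v\le2\lambda_v\quad\text{for archimedean $v$},\qquad|\alpha|_v\le\lambda_v\quad\text{for finite $v$}.
\end{equation}
Indeed, a point violating these bounds satisfies $|f_c(\alpha)|_v\ge\frac32|\alpha|_v$ in the first case and $|f_c(\alpha)|_v=|\alpha|_v^2$ in the second.

We denote by $M(R)$ the Mahler measure of a nonzero polynomial $R\in\Z[t]$. It is multiplicative, at least $1$, and at most the maximum of $|R|$ on the unit circle. If $R$ vanishes at $c$ to order at least $e$, then
\begin{equation}\label{mahler}
\log M(R)\ge e\,[\Q(c):\Q]\,h(c).
\end{equation}
These facts can be found in \cite[\S1.6]{bombieri-gubler}. We also need Siegel's lemma, in the following form, which is a consequence of \cite[Thm. 2.9.19]{bombieri-gubler}.

\begin{lem}\label{siegel_lem}
Consider $\ell$ linear forms over $K$ in $N\ge2\ell[K:\Q]$ variables. Suppose that the coefficients $a_1,\ldots,a_N$ of each form satisfy $\sum_vd_v\log\max(1,|a_1|_v,\ldots,|a_N|_v)\le\eta$. Then the forms have a common zero in $\Z^N\setminus\{0\}$ whose coordinates have absolute value at most $N\exp(\eta)$.
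\end{lem}

\subsection{Dynatomic polynomials}\label{dynatomic_section}
Throughout the article $z$ and $t$ are indeterminates, and
\[Z_i=f_t^i(z)\in\Z[z,t],\qquad\Psi(z,t)=(z^2+t,\,t).\]
The \textit{dynatomic polynomials} $\Phi_n\in\Z[z,t]$ are determined by the identities $Z_n-z=\prod_{d\mid n}\Phi_d$. Every periodic point of period $n$ under $f_c$ is a root of $\Phi_n(z,c)$. The converse holds when $c$ is an algebraic integer: the derivative of $f_c^n(z)-z$ at any of its roots is then congruent to $1$ modulo $2$, so all the roots are simple.

The degree of $\Phi_n$ in $z$ is $2,2,6$ for $n=1,2,3$, and is at least $2^n-2^{n/2+1}$ in general. Hence
\begin{equation}\label{dynatomic_degree}
\deg_z\Phi_n\ge2^{n-1}\quad\text{for all }n\ge1.
\end{equation}

\begin{thm}[Bousch {\cite[Chap. 3, Thm. 1]{bousch}}]\label{bousch_thm}
For every $n\ge1$, the polynomial $\Phi_n$ is irreducible in $\C[z,t]$.
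\end{thm}

Preperiods are much easier to control than periods, because a long tail forces ramification above $2$.

\begin{lem}\label{tail_lem}
Let $L$ be a field of characteristic $0$, let $E$ be a positive integer, and let $v:L^\times\to\frac1E\Z$ be a valuation with $v(2)=1$. Let $c\in L$ satisfy $v(c)\ge0$, and let $\alpha\in L$ have preperiod $m\ge1$ under $f_c$. Put $\beta=-f_c^{m-1}(\alpha)$. Then $\beta$ is periodic and nonzero, and
\[m\le v(\beta)+\log_2E+2.\]
\end{lem}
\begin{proof}
Let $\alpha_i=f_c^i(\alpha)$, and let $\beta_0,\beta_1,\ldots$ be the periodic orbit with $\beta_m=\alpha_m$. All of these elements are $v$-integral, and $\alpha_i\ne\beta_i$ for $i<m$. Since $\alpha_{m-1}^2=\beta_{m-1}^2$, we have $\beta_{m-1}=\beta\ne0$. For $i<m$ put $a_i=v(\alpha_i-\beta_i)$, so that $a_{m-1}=1+v(\beta)$. The identity
\[\alpha_{i+1}-\beta_{i+1}=(\alpha_i-\beta_i)(\alpha_i-\beta_i+2\beta_i)\]
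shows, for $i<m-1$, that $a_{i+1}=2a_i$ if $a_i<1$ and that $a_{i+1}\ge a_i+1$ if $a_i\ge1$. Let $j$ be the first index with $a_j\ge1$. If $j>0$, then $a_0\ge1/E$ and $2^{j-1}a_0<1$. In all cases, therefore, $j\le\log_2E+1$. The lemma follows because $1+v(\beta)=a_{m-1}\ge m-j$.
\end{proof}

\section{Auxiliary polynomials and their common zeros}\label{auxiliary_section}

Our auxiliary polynomials will have exponentially large degree. To keep their values at preperiodic points small, we write them in a basis adapted to the dynamics.

\textbf{Notation.} For an integer $b\ge0$ with binary expansion $b=\sum_{i\in I}2^i$, put $e_b=\prod_{i\in I}Z_i$. This polynomial is monic of degree $b$ in $z$, so the products $t^ae_b$ form a $\Z$-basis of $\Z[z,t]$. We let $\|F\|$ be the largest absolute value of a coordinate of $F$ in this basis, and we define the \textit{weight} of $t^ae_b$ to be $2a+\#I$. For $k\ge1$ let
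\[V_k=\bigoplus_{0\le a<k}\;\bigoplus_{0\le b<2^k}\Z\,t^ae_b.\]
The rank of $V_k$ is $k2^k\le4^k$, and its basis elements have weight at most $3k$. Since $e_b\circ\Psi=e_{2b}$, every $F\in V_k$ satisfies $F\circ\Psi\in V_{k+1}$ and $\|F\circ\Psi\|=\|F\|$.

\begin{lem}\label{taylor_lem}
Let $K$ be a number field, and let $\alpha,c\in K$ with $\alpha$ preperiodic under $f_c$. Let $F\in V_k$, and let $\theta$ be the coefficient of a term of total degree $\mu$ in the Taylor expansion of $F$ at $(\alpha,c)$. Then
\[|\theta|_v\le\|F\|(6\lambda_v)^{(3+\mu)k}\quad\text{for archimedean $v$},\qquad|\theta|_v\le\lambda_v^{(3+\mu)k}\quad\text{for finite $v$}.\]
\end{lem}
\begin{proof}
Suppose that $v$ is archimedean. Consider the closed polydisc of radius $r=(6\lambda_v)^{-k}$ about $(\alpha,c)$ in $\C_v^2$, and let $\delta_i$ be the supremum of $|Z_i-f_c^i(\alpha)|_v$ on it. We have $\delta_0=r$, and \eqref{escape} gives $\delta_{i+1}\le\delta_i(4\lambda_v+\delta_i)+r$. By induction, $\delta_i\le(6\lambda_v)^ir\le1$ for $i\le k$. On the polydisc we thus have $|Z_i|_v\le3\lambda_v$ and $|t|_v\le(3\lambda_v)^2$, and so
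\[|F|_v\le4^k\|F\|(3\lambda_v)^{3k}\le\|F\|(6\lambda_v)^{3k}.\]
Cauchy's inequality gives the first bound. For finite $v$ take $r=\lambda_v^{-k}$. The ultrametric inequality then gives $\delta_i\le\lambda_v^ir\le1$ and $|F|_v\le\lambda_v^{3k}$, and we conclude in the same way.
\end{proof}

By a \textit{curve} we mean an irreducible polynomial $\Gamma\in\Z[z,t]$ of positive degree in $z$, taken up to sign. The next proposition is a form of B\'ezout's theorem. It bounds both the number and the height of the points of an intersection.

\begin{prop}\label{bezout_prop}
Let $F,G\in V_k$ be nonzero, with $\|F\|,\|G\|\le B$. Let $\Gamma$ be a curve that divides $F$ but not $G$.
\begin{enumerate}
\item The polynomials $\Gamma$ and $G$ have at most $4k2^k$ common zeros in $\bar\Q^2$.
\item Every common zero $(\alpha,c)$ satisfies $[\Q(\alpha,c):\Q]\,h(c)\le2^{k+1}(\log B+10k)$.
\end{enumerate}
\end{prop}
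\begin{proof}
By Gauss's lemma, the resultant $R=\Res_z(\Gamma,G)\in\Z[t]$ is nonzero. Suppose that $\Gamma(z,c)$ and $G(z,c)$ have $e$ distinct common roots. Since $\Gamma(z,c)$ is not identically zero, we have $e\le\deg_z\Gamma$. Evaluation at these roots gives $e$ independent linear forms that annihilate the image of the Sylvester matrix at $t=c$. Hence $R$ vanishes at $c$ to order at least $e$. In the situation of (2) we may take $e=[\Q(\alpha,c):\Q(c)]$. In view of \eqref{mahler}, it is enough to find a nonzero multiple $R_1$ of $R$ in $\Z[t]$ such that
\begin{equation}\label{resultant_bounds}
\deg R_1\le4k2^k\qquad\text{and}\qquad\log M(R_1)\le2^{k+1}(\log B+10k).
\end{equation}

Let $u$ be a new indeterminate. The polynomial $\Res_z(F,G+u)\in\Z[t,u]$ is nonzero, and it is divisible by $\Res_z(\Gamma,G+u)$. Let $R_1\in\Z[t]$ be the coefficient of the lowest power of $u$ that occurs in it. Then $R$ divides $R_1$.

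To estimate $R_1$, specialize $t$ and $u$ to complex numbers with $|t|\ge9$ and $|u|=1$. Put $\lambda=|t|^{1/2}$, and let $J\subset\C$ be the set of points with bounded orbit under $f_t$. For $z\in J$ we have $|z|\le2\lambda$ and $|z|^2=|f_t(z)-t|\ge\lambda^2-2\lambda\ge1$. Any $Q\in\C[z]$ can be written as $Q_0(f_t(z))+zQ_1(f_t(z))$, where
\[Q_0(f_t(z))=\frac{Q(z)+Q(-z)}2,\qquad Q_1(f_t(z))=\frac{Q(z)-Q(-z)}{2z}.\]
Since $f_t^{-1}(J)=J$, both $Q_0$ and $Q_1$ are bounded on $J$ by $\sup_J|Q|$. By induction on the degree, every coordinate of $Q$ in the basis $(e_b)$ has absolute value at most $\sup_J|Q|$.

The change of basis from $(z^b)$ to $(e_b)$ is unitriangular. Therefore $\Res_z(F,G+u)$ is, up to sign, a determinant of size less than $2^{k+1}$ whose columns are the coordinate vectors of polynomials $e_bF$ and $e_b(G+u)$ with $b<2^k$. On $J$ these polynomials are bounded by $2k2^kB(2\lambda)^{4k}$. As $4k4^k\le16^k$, the determinant has absolute value at most
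\[\Big(2^{k+1}\cdot2k2^kB(2\lambda)^{4k}\Big)^{2^{k+1}}\le\Big(B\,(16|t|)^{2k}\Big)^{2^{k+1}}.\]
By Cauchy's inequality in $u$, the same bound holds for $|R_1(t)|$. Letting $t\to\infty$ gives the first inequality in \eqref{resultant_bounds}. Taking $|t|=9$ and using the maximum principle gives the second, since $\log144<5$.
\end{proof}

Let $\Gamma$ be a curve, and let $y$ be a root of $\Gamma$ in an algebraic closure of $\Q(t)$. The element $f_t(y)$ is a root of a unique curve $\Gamma^+$, which does not depend on the choice of $y$. For every $G\in\Z[z,t]$ we have
\begin{equation}\label{image_curve}
\Gamma^+\mid G\quad\text{if and only if}\quad\Gamma\mid G\circ\Psi,
\end{equation}
because both conditions say that $G(f_t(y),t)=0$. Taking $G=\Gamma^+$, we see that $\Gamma(P)=0$ implies $\Gamma^+(\Psi(P))=0$. Both of our main arguments will end with an application of the following proposition.

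\begin{prop}\label{finite_orbit_prop}
Let $\Gamma$ be a curve with $\deg_z\Gamma<2^k$, and suppose that the sequence $\Gamma,\Gamma^+,\Gamma^{++},\ldots$ takes only finitely many values. If $\Gamma(\alpha,c)=0$, then $\alpha$ is preperiodic under $f_c$, with period at most $k$ and preperiod at most $k+2$.
\end{prop}
\begin{proof}
A root $y$ of $\Gamma$ has finite orbit under $f_t$, say with preperiod $m$ and period $n$. Then $\Gamma$ divides $Z_{m+n}-Z_m$. Hence $\alpha$ has preperiod at most $m$ and period dividing $n$, and it remains to bound $m$ and $n$.

The field $L=\Q(t,y)$ has degree less than $2^k$ over $\Q(t)$, and it contains the root $f_t^m(y)$ of $\Phi_n$. Theorem \ref{bousch_thm} and \eqref{dynatomic_degree} give $2^{n-1}<2^k$, so $n\le k$.

Suppose that $m\ge1$. Extend the $2$-adic Gauss valuation of $\Q(t)$ to a valuation $v$ of $L$; its ramification index $E$ is less than $2^k$. The point $0$ is not periodic under $z^2+t$ over the residue field $\F_2(t)$, so every periodic point in $L$ has valuation $0$. Lemma \ref{tail_lem} now gives $m\le k+2$.
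\end{proof}

\section{Bounds for the period}\label{period_section}

\subsection{Periodic points over the 2-adic integers}
Let $\calO$ be the ring of integers of $\C_2$, and fix $n\ge1$. We study the set
\[X=\{(\alpha,c)\in\calO^2:f_c^n(\alpha)=\alpha\}.\]
The \textit{label} of a point $(\alpha,c)\in X$ is the residue of $f_c(\alpha)-\alpha$ in $\bar\F_2$. We will see that the points with a given label form a disc, and that the functions $Z_i$ extend to a disc of twice the radius with bounds independent of $i$. This is the source of property (2) below.

\begin{prop}\label{disc_prop}
For every label $\rho$ there is a multiplicative function $|\cdot|_\rho:\Z[z,t]\to[0,1]$ with the following properties.
\begin{enumerate}
\item If $P\in X$ has label $\rho$, then $|F(P)|_2\le|F|_\rho$ for all $F$.
\item If $F\in V_k$ vanishes at distinct points of $X$ with label $\rho$, and the multiplicities of $F$ at these points have sum at least $\mu$, then $|F|_\rho\le2^{3k-\mu}$.
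\item If $F\in\Z[t]$ is primitive, then $|F|_\rho=1$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $u=z^2-z+t$, $w=2z$, and $U_i=Z_{i+1}-Z_i$. We have
\[U_0=u,\qquad Z_i=z+U_0+\cdots+U_{i-1},\qquad U_{i+1}=U_i(U_i+2Z_i).\]
By induction, $U_i$ lies in the ring $\Z[w,u]$ and is congruent to $u^{2^i}$ modulo the ideal $(2,w)$. Hence $Z_n-z=T(w,u)$ for an integer polynomial $T$ satisfying
\[T(w,u)\equiv u+u^2+u^4+\cdots+u^{2^{n-1}}\pmod{(2,w)}.\]
The label $\rho$ is a root of the polynomial on the right, and it is a simple root because the derivative is $1$. Let $W\subset\calO$ be the ring of integers of the unramified extension of $\Q_2$ with residue field $\F_2(\rho)$. By Hensel's lemma there is a series $u_\rho\in W[[w]]$ with $T(w,u_\rho(w))=0$ and $u_\rho\equiv\rho$ modulo $(2,w)$. For $F\in\Z[z,t]$ put
\[F_\rho(z)=F\big(z,\;z-z^2+u_\rho(2z)\big).\]
This is a power series whose coefficients lie in $W$ and tend to $0$. We define $|F|_\rho$ to be its Gauss norm, that is, the largest absolute value of a coefficient. The Gauss norm is multiplicative.

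Let $(\alpha,c)\in X$ have label $\rho$. Both $\alpha^2-\alpha+c$ and $u_\rho(2\alpha)$ are roots of $T(2\alpha,u)$ that lift the simple root $\rho$, so they are equal. Thus $c$ is determined by $\alpha$ and $\rho$, and $F(\alpha,c)=F_\rho(\alpha)$. This proves (1).

For (2) we may assume that $F_\rho\ne0$. The series $(2Z_i)_\rho$ and $(4t)_\rho$ belong to $W[[2z]]$. Since the basis elements of $V_k$ have weight at most $3k$, the same is true of $2^{3k}F_\rho$. The coefficient of $z^i$ in $F_\rho$ therefore has absolute value at most $2^{3k-i}$. The given points have distinct first coordinates, so $F_\rho$ has at least $\mu$ zeros in $\calO$, counted with multiplicity. By the Weierstrass preparation theorem, the number of these zeros is the largest index $i$ at which the Gauss norm is attained. Hence $i\ge\mu$ and $|F|_\rho\le2^{3k-\mu}$.

In (3), the reduction of $F_\rho$ is $\bar F(z-z^2+\rho)$, where $\bar F\in\F_2[t]$ is nonzero. This is a nonzero polynomial, so $|F|_\rho=1$.
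\end{proof}

\begin{lem}\label{frobenius_lem}
Let $A\subset X\cap\bar\Q_2^2$ be a finite set that is stable under $\Gal(\bar\Q_2/\Q_2)$. Then $A$ and $\Psi(A)$ contain the same number of points with each label.
\end{lem}
\begin{proof}
The map $\Psi$ permutes $X$, and it squares labels because $U_1\equiv u^2$ modulo $(2,w)$. Let $\phi\in\Gal(\bar\Q_2/\Q_2)$ induce the Frobenius automorphism of $\bar\F_2$. Then $\phi$ permutes $A$ and also squares labels. Hence $\Psi\circ\phi^{-1}:A\to\Psi(A)$ is a bijection that preserves labels.
\end{proof}

\subsection{A bound in terms of the height}
Let $\alpha$ be periodic of period $n$ under $f_c$. We denote by $\nu$ the least positive integer such that $f_c^\nu(\alpha)$ is conjugate to $\alpha$ over $\Q(c)$. The map $f_c$ cyclically permutes the conjugacy classes that meet the cycle, so there are exactly $\nu$ of them, and each contains $n/\nu$ points of the cycle. In particular,
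\begin{equation}\label{nu_and_n}
\nu\le n\le\nu\,[\Q(\alpha,c):\Q(c)].
\end{equation}

\begin{thm}\label{small_height_thm}
Let $c$ be an algebraic number that is integral at every prime above $2$, and let $\alpha$ be periodic under $f_c$. With $D=[\Q(\alpha,c):\Q]$ and $H=\log6+h(c)/2$, we have
\[\nu<2^{11}H\log_2(64HD).\]
\end{thm}
\begin{proof}
Let $k$ be the integer with $32HD\le2^k<64HD$. We assume that
\begin{equation}\label{nu_large}
\nu\ge2^{11}kH
\end{equation}
and derive a contradiction.

Put $K=\Q(\alpha,c)$ and $P_j=(f_c^j(\alpha),c)$. Each $P_j$ generates $K$, so its images under the embeddings $K\to\C_2$ form a set $A_j\subset X$ with $D$ elements. The sets $A_0,\ldots,A_{\nu-1}$ are disjoint, $A_\nu=A_0$, and $A_{j+1}=\Psi(A_j)$. By Lemma \ref{frobenius_lem}, the proportion $p_\rho$ of points of $A_j$ with label $\rho$ does not depend on $j$. For $G\in\Z[z,t]$ define
\[\kappa(G)=-\sum_{p_\rho>0}p_\rho\log|G|_\rho\in[0,\infty].\]
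Then $\kappa(GG')=\kappa(G)+\kappa(G')$, and Proposition \ref{disc_prop}(1) gives
\begin{equation}\label{two_adic_sum}
\sum_{v\mid2}d_v\log|G(P_j)|_v=\frac1D\sum_{P\in A_j}\log|G(P)|_2\le-\kappa(G)\quad\text{for every }j.
\end{equation}

\underline{\textit{Step 1:}} \textit{Construction of $F$.} Let $\ell=\lfloor16kH\rfloor$. Then $\ell<\nu$, and $V_k$ has rank $k2^k\ge2\ell D$. By \eqref{escape}, the linear forms $F\mapsto F(P_j)$ on $V_k$ satisfy the hypothesis of Lemma \ref{siegel_lem} with $\eta=3k(\log2+h(c)/2)$. We obtain a nonzero $F\in V_k$ that vanishes at $P_0,\ldots,P_{\ell-1}$ and satisfies
\[\log\|F\|\le\eta+k\log4\le3kH.\]
We may assume that $F$ is primitive. Let $\mu_j\ge0$ be the multiplicity of $F$ at $P_j$, which is also its multiplicity at every point of $A_j$, and put $\mu=\mu_0+\cdots+\mu_{\nu-1}$. Every label $\rho$ with $p_\rho>0$ occurs in each of the sets $A_j$. Proposition \ref{disc_prop}(2) therefore gives
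\begin{equation}\label{kappa_lower}
\kappa(F)\ge(\mu-3k)\log2.
\end{equation}

\underline{\textit{Step 2:}} \textit{Factors that do not vanish at $P_j$.} We claim that
\begin{equation}\label{kappa_upper}
\kappa(G)\le(6+\mu_j)kH\quad\text{whenever $G$ divides $F$ in $\Z[z,t]$ and $G(P_j)\ne0$}.
\end{equation}
Let $\theta\in K$ be a nonzero Taylor coefficient of $F$ at $P_j$ of the lowest possible degree, namely $\mu_j$. Then $\theta=G(P_j)\theta'$, where $\theta'$ is the corresponding Taylor coefficient of $F/G$. Since $\theta'$ is integral above $2$, \eqref{two_adic_sum} shows that $\sum_{v\mid2}d_v\log|\theta|_v\le-\kappa(G)$. By Lemma \ref{taylor_lem}, the sum over the other places is at most $\log\|F\|+(3+\mu_j)kH$. The product formula now gives \eqref{kappa_upper}.

\underline{\textit{Step 3:}} \textit{$F$ vanishes at every $P_j$.} Since $\mu\ge\ell$, \eqref{kappa_lower} gives $\kappa(F)\ge12kH\log2>6kH$. If $F(P_j)$ were nonzero, this would contradict \eqref{kappa_upper} with $G=F$. Hence $\mu_j\ge1$ for all $j$, and $\mu\ge\nu$.

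\underline{\textit{Step 4:}} \textit{Some curve dividing $F$ vanishes on more than half of the sets $A_0,\ldots,A_{\nu-1}$.} Write $F=F_0\Gamma_1\cdots\Gamma_q$, where $F_0\in\Z[t]$ is primitive and the $\Gamma_i$ are curves, not necessarily distinct. By Proposition \ref{disc_prop}(3) we have $\kappa(F)=\sum_i\kappa(\Gamma_i)$. Suppose that each $\Gamma_i$ is nonzero at $\nu/2$ or more of the points $P_0,\ldots,P_{\nu-1}$. Apply \eqref{kappa_upper} to the product of those $\Gamma_i$ that are nonzero at $P_j$, and sum over $j$. This gives
\[\frac\nu2\,\kappa(F)\le(6\nu+\mu)kH\le7\mu kH.\]
Since $\mu\ge\nu\ge6k$, \eqref{kappa_lower} gives $\kappa(F)\ge\frac12\mu\log2$. It follows that $\nu\le28kH/\log2$, contrary to \eqref{nu_large}.

\underline{\textit{Step 5:}} \textit{Conclusion.} Let $\Gamma$ be any curve with the property stated in Step 4. The polynomial $F\circ\Psi$ vanishes on every $A_j$, so it has more than $\nu D/2$ zeros in common with $\Gamma$. Both $F$ and $F\circ\Psi$ lie in $V_{k+1}$, and
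\[4(k+1)2^{k+1}\le16k2^k<2^{10}kHD\le\nu D/2.\]
By Proposition \ref{bezout_prop}(1), $\Gamma$ divides $F\circ\Psi$. Thus $\Gamma^+$ divides $F$, by \eqref{image_curve}. Moreover, $\Gamma^+$ vanishes on $A_{j+1}$ whenever $\Gamma$ vanishes on $A_j$, so $\Gamma^+$ again has the property in Step 4. By induction, all of the curves $\Gamma,\Gamma^+,\Gamma^{++},\ldots$ divide $F$. Proposition \ref{finite_orbit_prop} now shows that the period $n$ of $\alpha$ is at most $k$. Since $\nu\le n$, this contradicts \eqref{nu_large}.
\end{proof}

\subsection{Parameters of large height}
To remove the dependence on $h(c)$ from Theorem \ref{small_height_thm}, we treat large heights separately. In this subsection $S$, $s$, and $c$ are as in Theorem \ref{general_thm}.

\begin{lem}\label{runge_lem}
Suppose that $h(c)>50$. Let $\alpha$ be preperiodic under $f_c$, let $D=[\Q(\alpha,c):\Q]$, and let $k$ be an integer with $2^k\ge8sD$. Then there is a nonzero $F\in V_k$ with $F(\alpha,c)=0$ and $\|F\|\le2^{19k}$.
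\end{lem}
\begin{proof}
Let $\sigma(y)=\sqrt{1+4y}=1+2y-2y^2+\cdots\in\Z[[y]]$. For a sequence of signs $\epsilon=(\epsilon_i)_{i\ge0}$, consider the map on sequences
\begin{equation}\label{contraction}
(w_i)_{i\ge0}\longmapsto\big(\epsilon_i\,\sigma(xw_{i+1})\big)_{i\ge0}.
\end{equation}
On sequences in $\Z[[x]]$ this map is an $x$-adic contraction. We denote its fixed point by $(w_i(x))$. Since $w_i^2=1+4xw_{i+1}$, the substitution
\[z=\frac{w_0(x)}{4x},\qquad t=-\frac1{16x^2}\]
sends $Z_i$ to $w_i(x)/4x$. If $x$ is a complex number with $|x|<1/16$, then \eqref{contraction} is a contraction, uniformly in $x$, on complex sequences bounded by $2$. Iterating it from the zero sequence shows that the series $w_i(x)$ converge on this disc, are bounded there by $2$, and give the unique fixed point. Likewise, if $v$ is finite and $x\in\C_v$ satisfies $|x|_v<1$, then $(w_i(x))$ is the unique fixed point among sequences bounded by $1$.

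Call a place $v$ of $\Q(\alpha,c)$ \textit{large} if it is archimedean with $\lambda_v>4$, or finite with $\lambda_v>1$. There are at most $sD$ large places, and none of them divides $2$. For each large $v$ choose $x_v\in\C_v$ with $c=-1/(16x_v^2)$, so that $|4x_v|_v=\lambda_v^{-1}$. The numbers $\omega_i=4x_vf_c^i(\alpha)$ satisfy $\omega_i^2=1+4x_v\omega_{i+1}$. By \eqref{escape}, they are bounded by $2$ if $v$ is archimedean and by $1$ if $v$ is finite. There is therefore a sequence of signs, depending on $v$, for which $\omega_i=w_i(x_v)$ for all $i$. Using these signs, we attach to each $F\in V_k$ the series
\[g_v(x)=(4x)^{3k}F\left(\frac{w_0(x)}{4x},\,-\frac1{16x^2}\right).\]
It satisfies $|F(\alpha,c)|_v=\lambda_v^{3k}|g_v(x_v)|_v$.

If $F$ is a basis element of $V_k$, then $g_v$ is, up to sign, the product of a nonnegative power of $4x$ and at most $k$ of the series $w_i$. It thus lies in $\Z[[x]]$ and is bounded by $2^k$ on the complex disc $|x|<1/16$. Its first $4k$ coefficients have absolute value at most $2^k16^{4k}=2^{17k}$. We now require that
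\[g_v(x)\equiv0\pmod{x^{4k}}\quad\text{for every large $v$}.\]
These are at most $4ksD\le\frac12k2^k$ linear conditions over $\Q$. By Lemma \ref{siegel_lem} they have a nonzero solution $F\in V_k$ with $\|F\|\le4^k2^{17k}=2^{19k}$.

It remains to show that $F(\alpha,c)=0$. At a large finite place we have $|g_v(x_v)|_v\le\lambda_v^{-4k}$. Hence $|F(\alpha,c)|_v\le\lambda_v^{-k}$, and this also holds at the other finite places. At a large archimedean place, $g_v$ is bounded by $4^k\|F\|2^k\le2^{22k}$ on the disc $|x|<1/16$. The Schwarz lemma gives $|g_v(x_v)|_v\le2^{22k}(4/\lambda_v)^{4k}$, so $|F(\alpha,c)|_v\le2^{30k}\lambda_v^{-k}$. At the other archimedean places $\lambda_v\le4$, and Lemma \ref{taylor_lem} gives
\[|F(\alpha,c)|_v\le2^{19k}(6\lambda_v)^{3k}\le2^{35k}\lambda_v^{-k}.\]
If $F(\alpha,c)$ were nonzero, the product formula would give $h(c)/2\le35\log2<25$, contrary to our hypothesis.
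\end{proof}

\begin{thm}\label{large_height_thm}
Let $\alpha$ be preperiodic under $f_c$, let $D=[\Q(\alpha,c):\Q]$, and put $k=\lceil\log_2(8sD)\rceil$. If $h(c)>2^{12}sk$, then $\alpha$ has period at most $k$ and preperiod at most $k+2$.
\end{thm}
\begin{proof}
For $j\ge0$ put $P_j=(f_c^j(\alpha),c)$, $D_j=[\Q(P_j):\Q]$, and $k_j=\lceil\log_2(8sD_j)\rceil$. Then $k=k_0\ge k_1\ge\cdots$. By Lemma \ref{runge_lem} there are nonzero polynomials $F_j\in V_{k_j}$ with $F_j(P_j)=0$ and $\|F_j\|\le2^{19k_j}$. We choose $F_j$ to depend only on the point $P_j$, so that only finitely many polynomials occur.

Some irreducible factor $\Gamma_0$ of $F_0$ vanishes at $P_0$. Write $F_0=\sum_bq_b(t)e_b$. If $\Gamma_0$ belonged to $\Z[t]$, then $c$ would be a root of a nonzero $q_b$, and \eqref{mahler} would give $h(c)\le\log(k2^{19k})<14k$. Hence $\Gamma_0$ is a curve. Put $\Gamma_{j+1}=\Gamma_j^+$, so that $\Gamma_j(P_j)=0$ for all $j$.

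We show by induction that $\Gamma_j$ divides $F_j$. Suppose that this holds for $j$ but not for $j+1$. By \eqref{image_curve}, $\Gamma_j$ does not divide $F_{j+1}\circ\Psi$. These two polynomials vanish at $P_j$, and both $F_j$ and $F_{j+1}\circ\Psi$ lie in $V_{k_j+1}$. Proposition \ref{bezout_prop}(2) gives
\[D_j\,h(c)\le2^{k_j+2}\big(19k_j\log2+10(k_j+1)\big)\le64sD_j\cdot34k_j<2^{12}skD_j,\]
which is a contradiction. The sequence $(\Gamma_j)$ therefore takes only finitely many values, and Proposition \ref{finite_orbit_prop} completes the proof.
\end{proof}

\subsection{Proofs of the main results}
In this subsection the constants implied by $\ll$ are absolute.

\begin{proof}[Proof of Theorem \ref{general_thm}]
Put $\Lambda=\log(2sD)$ and $k=\lceil\log_2(8sD)\rceil\ll\Lambda$. If $h(c)>2^{12}sk$, then all the assertions follow from Theorem \ref{large_height_thm} and \eqref{nu_and_n}. We may therefore assume that $H\ll s\Lambda$.

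If $\alpha$ is periodic, Theorem \ref{small_height_thm} gives $\nu\ll s\Lambda^2$, and the bound for $n$ follows from \eqref{nu_and_n}. If $m\ge1$, we obtain the bound for $n$ by applying this to $f_c^m(\alpha)$, which lies in $\Q(\alpha,c)$. To bound $m$, put $\beta=-f_c^{m-1}(\alpha)$, which is nonzero. By \eqref{escape} and the product formula,
\[\sum_{v\mid2}d_v\log|\beta|_v\ge-\log2-\tfrac12h(c)\ge-H.\]
Hence there is a valuation of $\Q(\alpha,c)$, normalized by $v(2)=1$, with $v(\beta)\le H/\log2$. Its ramification index is at most $D$. Lemma \ref{tail_lem} gives $m\le H/\log2+\log_2D+2\ll s\Lambda$.
\end{proof}

Theorem \ref{main_thm} is the case in which $S$ is empty and $\alpha\in\Q(c)$.

\begin{proof}[Proof of Corollary \ref{factor_cor}]
Let $\alpha$ be a root of an irreducible factor of degree $e$. We may assume that $e\le n$. As noted in \S\ref{dynatomic_section}, $\alpha$ is periodic of period $n$. Theorem \ref{general_thm} gives $n\ll e(\log2de)^2\le e(\log2dn)^2$.
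\end{proof}

\begin{proof}[Proof of Theorem \ref{marked_thm}]
The parameter $c$ is a root of the monic polynomial $f_t^n(\alpha)-\alpha$, so it is an algebraic integer. At an archimedean place, the equation $c=f_c(\alpha)-\alpha^2$ and \eqref{escape} give $\lambda_v^2\le2\lambda_v+|\alpha|_v^2$. Thus $\lambda_v\le2+|\alpha|_v\le3\max(1,|\alpha|_v)$, and so $H\le H_\alpha:=h(\alpha)+\log18$. Put $a=[\Q(\alpha):\Q]$. By Theorem \ref{small_height_thm} and \eqref{nu_and_n},
\[n\le2^{11}aH_\alpha\log_2\big(64aH_\alpha[\Q(c):\Q]\big).\]
We may therefore take $A=1/(64aH_\alpha)$ and $B=2^{1/(2^{11}aH_\alpha)}$.
\end{proof}

\section{A quantitative form of the uniform boundedness conjecture}\label{conj_section}

The polynomial $\Phi_n(0,t)\in\Z[t]$ is monic, and its degree $\frac12\deg_z\Phi_n$ lies between $1$ and $2^{n-1}$. Let $c$ be one of its roots and put $D=[\Q(c):\Q]$. Then $0\in\Q(c)$ has period
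\[n\ge1+\log_2D\]
under $f_c$, and $D\to\infty$ as $n\to\infty$ by \eqref{local_bound}. So the logarithm in Theorem \ref{main_thm} is necessary. The roots of unity mentioned in \S\ref{intro_section} show that the factor $[\Q(\alpha,c):\Q(c)]$ in Theorem \ref{general_thm} is necessary as well. We expect that these two families account for all growth of the period.

\begin{conj}\label{log_conj}
There is an absolute constant $C$ such that, for every number field $K$ of degree $D$ and every $c\in K$, every cycle of $f_c$ in $K$ has length at most $C\,[K:\Q(c)]\log2D$.
\end{conj}

Doyle and Poonen \cite{doyle-poonen} showed that the Morton-Silverman conjecture for quadratic polynomials reduces to a bound on periods, so it would follow from Conjecture \ref{log_conj}. For algebraic integers $c$, Theorem \ref{general_thm} proves the conjectured bound up to one factor of $\log2D$. Among algebraic integers, that factor can be removed at both ends of the range of heights. Theorem \ref{small_height_thm} does so when $h(c)$ is at most a fixed constant, and Theorem \ref{large_height_thm} does so when $h(c)>2^{12}\lceil\log_28D\rceil$.

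\subsection*{Concluding remarks}
Three questions remain. The first is whether the extra logarithm can be removed for intermediate heights. The second is whether the total number of preperiodic points in $\Q(c)$ is also bounded by a power of $\log2D$; our argument controls the length of each orbit, but not the number of cycles. The third concerns parameters that are not integral above $2$. When $|c|_2>4$, periodic points of all periods lie in one finite extension of $\Q_2(c)$, so Frobenius no longer imitates the dynamics. A proof of Conjecture \ref{log_conj} along these lines would need a replacement for Lemma \ref{frobenius_lem} in that case, and also a way to remove the dependence on $s$.

\end{document}
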